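# Nonvanishing of universal Banach modules for split $p$-adic groups

Claude

*Autonomous unpublished manuscript*

Let $G$ be a split reductive group over a finite extension $L$ of $\mathbb Q_p$, let $U$ be a hyperspecial maximal compact subgroup, and let $\rho$ be an irreducible algebraic representation of highest weight $\xi$. Schneider and Teitelbaum ([ST]) computed the Banach-Hecke algebra $\mathcal B$ which acts on the completion $B_U^G(\rho)$ of $\mathrm{ind}_U^G(\rho)$. They related its characters $\zeta$ to the Frobenius classes of the crystalline Galois parameters whose Hodge type is given by $\xi$. They proposed that the Banach representations belonging to these parameters should all be found through

$$B_{\xi,\zeta}:=K_\zeta\,\widehat\otimes_{\mathcal B}\,B_U^G(\rho).$$

The proposal has content only if $B_{\xi,\zeta}\neq0$. This was left open in [ST] and was conjectured by Breuil and Schneider ([BS]). We prove it for groups of every type and fields of arbitrary ramification, for weights up to the order of magnitude of the cardinality $q=p^d$ of the residue field, provided $p$ exceeds a bound that depends only on the root system.

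As in [BS] we allow $\rho=\bigotimes_\tau\rho_\tau$ to be $\mathbb Q_p$-rational, with one highest weight $\xi_\tau$ for each embedding $\tau$ of $L$ into the coefficient field $K$. Fix any embedding $\tau_0$ of the maximal unramified subfield $L_0$. Define $0\le j(\tau)<d$ by $\tau|L_0=\tau_0\varphi^{j(\tau)}$, where $\varphi$ is the Frobenius, and put

$$\tilde\xi:=\sum_\tau p^{j(\tau)}\xi_\tau .$$

For a sum of simple roots $\nu=\sum\nu_i\alpha_i$ we call $|\nu|:=\max\nu_i$ its *size*. Let $r$ be the semisimple rank of $G$, let $m$ be the largest size of a positive root, and let $w_0$ be the longest element of the Weyl group.

**Theorem:** *Suppose that*

$$|\tilde\xi-w_0\tilde\xi|+(r-1)\,m\,\frac qp<q. \tag{H}$$

*Then $B_{\xi,\zeta}\ne0$ for every character $\zeta$ of $\mathcal B$.*

We have $m=1$ in type $A$, $m\le2$ for the classical groups, and $m\le 6$ always. In the setting of [ST], where $\rho$ is $L$-rational, we may take $\tilde\xi=\xi$. Given $G$ and an *arbitrary* $\xi$, the conjecture therefore holds

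- for every $p>(r-1)m$ and every $L$ with $q>p\,|\xi-w_0\xi|$;
- for every $L$, as soon as $p>(r-1)m+|\xi-w_0\xi|$.

For $GL_2(\mathbb Q_p)$ the basic result is due to Berger and Breuil ([BB]). For $GL_2(L)$ there are the results of Vignéras, De Ieso and Assaf ([Vig], [DI], [Ass]), and for $GL_3(L)$ with $\rho=1$ the nonvanishing follows from [BO]. For $GL_n$ the patching method of [CEG] proves many cases by global means. The closest predecessor of our theorem is the work of Große-Klönne ([GK]). He treats all split groups with connected center when $L=\mathbb Q_p$ and $\xi$ lies in the closed bottom $p$-alcove, and also $\rho=1$ in semisimple rank two. Over $\mathbb Q_p$ we add essentially nothing to this. What is new is that $L$ is arbitrary and that the bound on the weight grows with $q$ rather than with $p$.

We fall short of the full conjecture. Nothing is claimed when (H) fails, and we do not construct admissible quotients of $B_{\xi,\zeta}$.

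The method of [GK] is to prove freeness of integral universal modules, by showing that certain complexes of representations of a compact unipotent group are exact. From that paper we take the idea of testing such complexes by group cohomology. But the complexes which arise here are not exact in general (see the example in section 3), and we do not prove freeness. Instead we construct one bounded measure on the basic affine space of $G$ which annihilates the images of all Radon transforms of rank one. Its generating series is an analytic family of bounded Hecke eigenfunctionals.

The measure is built one vertex of the building at a time (section 5), and each step is an interpolation problem. In sections 2 and 3 we filter the continuous functions by their degree in Witt vector coordinates and show that all obstructions to this problem are polynomial. A symmetry under the Weyl group produces a gap in the possible degrees of obstructions, and a homological estimate shows that nothing lies beyond the gap. In section 4 we show that polynomial obstructions extend from the big cell to the whole flag variety. This forces them to vanish on our data, so they never have to be computed. The theorem is deduced in section 6.

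In all that follows $o$ is the ring of integers of $L$ and $\pi$ is a prime element. The field $K$ is a finite extension of $\mathbb Q_p$ receiving all embeddings of $L$, with ring of integers $\mathcal O$, prime element $\varpi$ and residue field $k$. Enlarging $K$ does not affect the theorem.

## 1. Radon transforms

We fix a split model of $G$ over $o$ with $U=G(o)$, and opposite Borel subgroups $P=TN$ and $\bar P=T\bar N$. Algebraic groups and their groups of $L$-points are denoted by the same letter. Let $W$ be the Weyl group, $\Lambda$ the cocharacter group of $T$, and $\eta$ half the sum of the positive roots. The simple roots $\alpha_i$ and the simple reflections $w_i$ are indexed by $S=\{1,\dots,r\}$.

For $J\subseteq S$ we have the opposite parabolic subgroups $M_JN_J\supseteq P$ and $\bar P_J=M_J\bar N_J$. We put $N^J:=N\cap M_J$ and $\bar N^J:=\bar N\cap M_J$, and we write $i$ for $\{i\}$ in such indices.

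Let $E$ be the space of $\rho$. We view $\xi$ as the character $\prod_\tau\tau\circ\xi_\tau$ of $T$, and also of $\bar P$. Fix a nonzero linear form $\langle\ \rangle$ on $E$ with $\langle bv\rangle=\xi(b)\langle v\rangle$ for $b\in\bar P$. It factors through the space $E_i$ of $\bar N_i$-coinvariants, which is the irreducible representation of $M_i$ of highest weight $\xi$.

The space $\mathrm{ind}_U^G(\rho)$ consists of the compactly supported $f:G\to E$ with $f(gu)=u^{-1}f(g)$, and it carries a sup-norm. Its endomorphism ring is the spherical Hecke algebra $\mathcal H$, acting by

$$(\psi*f)(g)=\sum_{h\in G/U}\psi(h)\,hf(gh).$$

We use the Satake map

$$S_\xi(\psi):=\sum_{\lambda\in\Lambda}\xi(\lambda(\pi))\sum_{n\in N/N(o)}\psi(\lambda(\pi)n)\,e^\lambda\in K[\Lambda]$$

and the cocycle $\gamma(w,\lambda):=q^{\langle\eta,w\lambda-\lambda\rangle}\,\xi((w\lambda-\lambda)(\pi))$. Up to a rescaling of the $e^\lambda$, the following facts are proved in [ST] §§2–3 and [BS] §2.

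**(S1)** $S_\xi$ identifies $\mathcal H$ with the invariants of $K[\Lambda]$ under the twisted action $w\cdot e^\lambda=\gamma(w,\lambda)e^{w\lambda}$.

**(S2)** The twisted orbit sums $\sigma_\lambda=\sum_{w\in W/W(\lambda)}w\cdot e^\lambda$, for antidominant $\lambda$ with stabilizer $W(\lambda)$, form an orthonormal basis of the completion $\mathcal B$ of $\mathcal H$.

**(S3)** The characters of $\mathcal B$ are those induced by the homomorphisms $z:\Lambda\to\bar K^\times$ such that $|z(\lambda)|\le|\gamma(w,\lambda)|$ whenever $w\lambda$ is antidominant.

The formula for $\gamma$ shows that

$$\sigma_\lambda\equiv e^\lambda \mod \varpi\mathcal O[\Lambda]. \tag{1}$$

Let $\mathcal I$ be the space of continuous functions $F:G\to K$ which have compact support modulo $\bar N$ and satisfy $F(gtn)=\xi(t)^{-1}F(g)$ for $t\in T(o)$ and $n\in\bar N$. We give it the sup-norm. The group $G$ acts by left translations, and $\Lambda$ acts isometrically by $(e^\lambda F)(g):=F(g\lambda(\pi))$.

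Let $\mathcal J_i$ be the space of continuous functions $\phi:G\to E_i$ which have compact support modulo $\bar N_i$ and satisfy $\phi(gb)=b^{-1}\phi(g)$ for $b\in M_i(o)\bar N_i$. The locally finite sums

$$Rf(g):=\sum_{n\in\bar N/\bar N(o)}\langle f(gn)\rangle,\qquad R_i\phi(g):=\sum_{n\in\bar N^i/\bar N^i(o)}\langle\phi(gn)\rangle$$

define $G$-equivariant maps $R:\mathrm{ind}_U^G(\rho)\to\mathcal I$ and $R_i:\mathcal J_i\to\mathcal I$. The map $R$ is bounded. We put $\mathcal I_i:=R_i(\mathcal J_i)$.

**Lemma 1.1:** *i. $R(\psi*f)=S_\xi(\psi)Rf$;*

*ii. the image of $R$ lies in every $\mathcal I_i$;*

*iii. $\mathcal I_i$ is stable under the elements of $K[\Lambda]$ fixed by the twisted action of $w_i$.*

Proof: i. A change of variables gives

$$R(\psi*f)(g)=\sum_{h\in G/U}\Big(\sum_{n\in\bar N(o)\backslash\bar N}\psi(nh)\Big)\langle hf(gh)\rangle .$$

Write $h=tn'$ with $t=\lambda(\pi)$ and $n'\in\bar N/\bar N(o)$. The inner sum does not depend on $n'$. It equals $\sum_{n\in N/N(o)}\psi(tn)$, because the Chevalley anti-involution fixes $T$ pointwise, interchanges $N$ and $\bar N$, and preserves every double coset of $U$. Summing over $n'$ gives the assertion.

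ii. We have $Rf=R_i\phi$, where $\phi(g)$ is the sum of the images in $E_i$ of the $f(gn)$ for $n\in\bar N_i/\bar N_i(o)$.

iii. The spherical Hecke algebra of $M_i$ acts on $\mathcal J_i$ through its action on the functions $\phi(g\,\cdot)|M_i$. Now apply i. and (S1) to $M_i$. The cocycle for $M_i$ is the restriction of $\gamma$, since $\langle\eta,\check\alpha_i\rangle=1$. ∎

Let $C(U)\subseteq\mathcal I$ be the module of $\mathcal O$-valued functions supported on $U\bar N$. We regard them as functions on $U$. Let $F_i(U)\subseteq C(U)$ consist of those of the form $R_i\phi$ with $\phi$ supported on $U\bar N_i$. Equivalently, these are the $\mathcal O$-valued functions

$$u\longmapsto\langle\phi(u)\rangle,\qquad\text{with }\phi:U\to E_i\text{ continuous and }\bar P_i(o)\text{-equivariant}.$$

The translates of $\langle\ \rangle$ by $N^i(o)$ span the dual of $E_i$. So $\phi(u)$ is determined by the restriction of this function to $uN^i(o)$.

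## 2. Continuous functions and Witt vectors

From now on we assume (H), and we put

$$D:=|\tilde\xi-w_0\tilde\xi|,\qquad c:=mq/p .$$

The corresponding numbers for a Levi subgroup $M_J$ are at most $D$ and $c$, so all our results also apply to $M_J$. Objects formed for $M_J$ receive the superscript $J$.

Let $\mathbb W$ denote the $p$-typical Witt vectors, with ghost components $\mathrm{gh}_j$ and Teichmüller map $[\ ]$. Let $o_0$ be the ring of integers of $L_0$. There is a ring homomorphism $o_0\to\mathbb W(\mathcal O)$ with ghost components $\tau_0\varphi^j$. For an $\mathcal O$-algebra $A$ and an affine $o$-scheme $H$ we put

$$\mathbf o(A):=o\otimes_{o_0}\mathbb W(A),\qquad \mathbf H(A):=H(\mathbf o(A)).$$

This is a version of the Greenberg transform, or of Buium's arithmetic jet space ([Bui]). Note that $H(o)\subseteq\mathbf H(\mathcal O)$.

For $j\ge 0$ with $j\equiv j(\tau)\bmod d$ we have the ring homomorphism $\mathrm{gh}_{j,\tau}:=\tau\otimes\mathrm{gh}_j:\mathbf o(A)\to A$, which extends $\tau$. If $A$ is a $K$-algebra these maps identify $\mathbf o(A)$ with $\prod_{(j,\tau)}A$. We abbreviate $\mathrm{gh}_\tau:=\mathrm{gh}_{j(\tau),\tau}$. By means of the $\mathrm{gh}_\tau$ we extend $\xi$ to a character of $\bar{\mathbf P}$, and $E_i$ to a representation of the generic fiber of $\bar{\mathbf P}_i$.

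Write an element of $\mathbf N$ as $\prod_{\beta>0}x_\beta(y_\beta)$, where the $x_\beta$ are the root homomorphisms and

$$y_\beta=\sum_{0\le a<[L:L_0]}\pi^a\otimes(X_{\beta,a,0},X_{\beta,a,1},\dots).$$

Then $\mathcal O[\mathbf N]$ is the polynomial ring in the $X_{\beta,a,j}$. We grade it by $\deg X_{\beta,a,j}:=p^j\beta$. This grading comes from conjugation by the Teichmüller points of $T$. So it is independent of the order of the factors and compatible with the group law. The *height* of a degree $\sum\nu_i\alpha_i$ is $\sum\nu_i$. A monomial is called *reduced* if all its exponents are less than $q$.

Let $C$ be the module of continuous functions $N(o)\to\mathcal O$. By a *measure* on $N(o)$ we mean an $\mathcal O$-linear form on $C$. Let $C_s\subseteq C$ be the image of the polynomials of height $\le s$, and put $\mathrm{gr}\,C:=\bigoplus C_s/C_{s-1}$.

**Lemma 2.1:** *i. The reduced monomials form an orthonormal basis of $C$, and those of height $\le s$ form a basis of $C_s$;*

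*ii. $\mathrm{gr}\,C$ is a quotient of $\mathcal O[\mathbf N]$ as a Hopf algebra graded by the root lattice, and the quotient map is bijective in all degrees of size $<q$;*

*iii. $k\otimes\mathrm{gr}\,C=k[\mathbf N]/(X_{\beta,a,j}^q)$.*

Proof: Modulo $\varpi$ the functions $X_{\beta,a,j}$ are the Witt coordinates on the copies of $o_0=\mathbb W(\mathbb F_q)$. They identify $N(o)$ with a product of copies of $\mathbb F_q$. Hence the reduced monomials form a basis of $C/\varpi C$, and therefore an orthonormal basis of $C$. (This is the digit principle of [Con].)

Over $K$ we may use the ghost components of the Witt vectors $(X_{\beta,a,j})_j$ as variables. The components with indices $j$ and $j+d$ agree on $N(o)$. So $K\otimes C_s$ is spanned by the monomials of height $\le s$ in the ghost components with $j<d$. By the identity

$$\prod_{j\ge0}\frac{1-t^{qp^j}}{1-t^{p^j}}=\prod_{0\le j<d}\frac1{1-t^{p^j}} \tag{2}$$

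there are exactly as many of these as there are reduced monomials of height $\le s$. The latter span a saturated submodule of $C$, and i. follows.

We also see that $\mathrm{gr}\,C$ is $\mathcal O$-free and that $K\otimes\mathrm{gr}\,C$ is the coordinate ring of the direct factor of $\mathbf N_K$ belonging to the indices $j<d$. This gives the first half of ii. The second half holds because every monomial of size $<q$ is reduced. Finally iii. follows from i. and the congruence $X^q_{\beta,a,j}\equiv X_{\beta,a,j}\bmod\varpi C$. ∎

Let $\mathcal A=\bigoplus_\nu\mathcal A_\nu$ be the graded $\mathcal O$-dual of $\mathrm{gr}\,C$. It is an algebra under convolution, with $\mathcal A_0=\mathcal O$. We say that a graded module has size $\le x$ if it vanishes in all degrees of size $>x$.

**Lemma 2.2:** *The algebra $\mathcal A$ is generated by homogeneous elements of size $\le c$. If $M$ is a graded $\mathcal A$-module of size $\le D$ which is finitely generated over $\mathcal O$, then $\mathrm{Tor}_n^{\mathcal A}(k,M)$ has size $\le D+nc$.*

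Proof: By Nakayama's lemma and dévissage it suffices to show that $\mathrm{Tor}_n^{k\otimes\mathcal A}(k,k)$ has size $\le nc$. This space is dual to $H^n(\mathcal K,k)$, where $\mathcal K:=\mathrm{Spec}(k\otimes\mathrm{gr}\,C)$. By Lemma 2.1.iii the group scheme $\mathcal K$ has a central series whose quotients are copies of the $d$-th Frobenius kernel $\mathbb W_{(d)}$ of $\mathbb W_k$, each attached to a positive root $\beta$.

A homomorphism $\mathbb W_{(d)}\to\mathbb G_a$ kills the image of the Verschiebung, so it is a linear combination of the $X_0^{p^j}$ with $j<d$. Hence the graded dual of $k[\mathbb W_{(d)}]$ is a commutative algebra generated by $d$ elements, of degrees $p^j\beta$. By (2) it is the polynomial ring on them. So $H^*(\mathbb W_{(d)},k)$ is an exterior algebra on classes in $H^1$ of size $\le p^{d-1}m=c$. The Hochschild–Serre spectral sequences of the central series finish the proof. ∎

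Let $V_i\subseteq\mathcal O[\mathbf N^i]$ consist of the elements of the form $n\mapsto\langle n^{-1}v\rangle$ with $v\in E_i$. Its $K$-span has as a basis the products $\prod_\tau\mathrm{gh}_\tau(y_{\alpha_i})^{a_\tau}$ with $0\le a_\tau\le\langle\xi_\tau,\check\alpha_i\rangle$. So $V_i$ is a graded direct summand of size $\le\langle\tilde\xi,\check\alpha_i\rangle\le D<q$. By Lemma 2.1.i it is also the module of all $\mathcal O$-valued functions on $N^i(o)$ of the form $\langle n^{-1}v\rangle$. Using $N=N_iN^i$ we put

$$\mathbf F_i:=\mathcal O[\mathbf N_i]\otimes V_i\subseteq\mathcal O[\mathbf N],\qquad F_i:=C(N_i(o),\mathcal O)\otimes V_i\subseteq C .$$

Both are stable under left translations, and restriction to $N(o)$ maps $F_i(U)$ into $F_i$.

The products of the reduced monomials on $N_i$ with a homogeneous basis of $V_i$ form an orthonormal basis of $F_i$. So $\mathrm{gr}\,F_i$ is the image of $\mathbf F_i$ and is a graded direct summand of $\mathrm{gr}\,C$. For $J\subseteq S$ we obtain the graded left ideal

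$$Z_J:=\bigcap_{i\in J}(\mathrm{gr}\,F_i)^\perp\subseteq\mathcal A .$$

The decomposition $N=N_JN^J$ shows that $\mathcal A$ is a free right $\mathcal A^J$-module, with a basis dual to the reduced monomials on $N_J$, and that

$$Z_I=\mathcal A\otimes_{\mathcal A^J}Z_I^J\qquad\text{for } I\subseteq J. \tag{3}$$

## 3. An interpolation problem

The inclusions between the $Z_J$, taken with the usual signs, form a complex

$$Z_\bullet:\qquad Z_S\longrightarrow\bigoplus_{|J|=r-1}Z_J\longrightarrow\cdots\longrightarrow\bigoplus_iZ_i\longrightarrow\mathcal A ,$$

with $\mathcal A$ in homological degree $0$. We bound its homology by comparison with the scheme $\mathbf N$, in the spirit of the generic cohomology of [CPSK].

**Lemma 3.1:** *The complex $Z_\bullet$ is exact in every degree $\nu$ with $D<|\nu|<q$.*

Proof: Let $\mathbf F_J$ be the saturation of $\sum_{i\in J}\mathbf F_i$ in $\mathcal O[\mathbf N]$, and let $Q^\bullet$ be the cochain complex formed by the quotients $\mathcal O[\mathbf N]/\mathbf F_J$. In each degree $\nu$ it consists of finite free $\mathcal O$-modules. For $|\nu|<q$ it is dual to $Z_\bullet$, by Lemma 2.1.ii. So it suffices to show that the set

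$$\Xi:=\{\tilde\xi-\nu: Q^\bullet\text{ is not exact in degree }\nu\}$$

is $W$-stable. Indeed, for $\tilde\xi-\nu\in\Xi$ we then have $w_0(\tilde\xi-\nu)\le\tilde\xi$, which means $\nu\le\tilde\xi-w_0\tilde\xi$.

We extend functions on $\mathbf N$ to the big cell $\mathbf N\bar{\mathbf P}$ by

$$f(nb):=\xi(b)^{-1}f(n). \tag{4}$$

Then $K[\mathbf N]=\bigotimes_{(j,\tau)}K[N]$ is a module, by left translation, for the direct sum over all $(j,\tau)$ of copies of $\mathrm{Lie}\,G$. The factor with index $(j,\tau)$ is the dual Verma module of highest weight $\xi_\tau$ if $j=j(\tau)$, and of highest weight $0$ otherwise. A vector of weight $(\mu_{j,\tau})$ and degree $\nu$ satisfies

$$\sum p^j\mu_{j,\tau}=\tilde\xi-\nu. \tag{5}$$

The subspace $K\mathbf F_i$ is a tensor product of spaces of sections, over $N_i$, of homogeneous vector bundles on $G/\bar P_i$. So it is a submodule, and the copies of $\mathrm{Lie}\,M_i$ act locally finitely on it. Any given vector is killed by almost all copies.

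For a root $\alpha$ the points $x_\alpha(\pm[t])\in\mathbf G(\mathcal O[[t]])$ are trivial modulo $t$. Hence they preserve the big cell modulo every power of $t$, and they act by maps $\mathcal O[\mathbf N]\to\mathcal O[\mathbf N][[t]]$. In terms of the root vectors $Y_{\alpha,j,\tau}$ these maps are

$$\exp\Big(\pm\sum_{(j,\tau)}t^{p^j}Y_{\alpha,j,\tau}\Big). \tag{6}$$

The coefficients of these series therefore preserve every $\mathbf F_J$.

Fix $i$. The complex $Q^\bullet$ is quasi-isomorphic to its subcomplex formed by the torsion free modules $\mathbf F_{J\cup\{i\}}/\mathbf F_J$ with $i\notin J$. After inverting $p$ these modules are quotients of $K\mathbf F_i$. For $\alpha=\pm\alpha_i$ the series (6) are therefore polynomial on each of their elements, and we may put $t=1$. We obtain automorphisms $\exp(\pm Y_\alpha)$ of this subcomplex, where $Y_\alpha:=\sum Y_{\alpha,j,\tau}$.

The automorphism $\exp(Y_{\alpha_i})\exp(-Y_{-\alpha_i})\exp(Y_{\alpha_i})$ acts on the weights by $w_i$ in every factor. By (5) the set $\Xi$ is stable under $w_i$. ∎

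**Proposition 3.2:** *i. The homology of $Z_\bullet$ has size $\le D$;*

*ii. $\mathrm{Tor}_n^{\mathcal A}(k,Z_S)$ has size $\le D+(n+r)c$.*

Proof: We use induction on $r$, the case $r=0$ being trivial. Let $Z'_\bullet\subseteq Z_\bullet$ be the subcomplex obtained by omitting $Z_S$. By (3) and by assertion ii. for the proper Levi subgroups,

$$H_n(k\otimes^{\mathbb L}_{\mathcal A}Z'_\bullet)\text{ has size}\le D+nc\quad\text{for all } n. \tag{7}$$

i. For $r=1$ the only homology is the dual of $V_1$. Let $r\ge2$. Since $Z_S$ is the intersection of the $Z_J$ with $|J|=r-1$, the homology $H_n$ of $Z_\bullet$ vanishes for $n\ge r-1$. For $n\le r-2$ it agrees with that of $Z'_\bullet$.

Let $n\le r-2$, and suppose that $H_0,\dots,H_{n-1}$ have size $\le D$. Consider the spectral sequence

$$\mathrm{Tor}_a^{\mathcal A}(k,H_b(Z'_\bullet))\Longrightarrow H_{a+b}(k\otimes^{\mathbb L}_{\mathcal A}Z'_\bullet).$$

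The differentials into $k\otimes_{\mathcal A}H_n$ come from the $\mathrm{Tor}_{n-b+1}^{\mathcal A}(k,H_b)$ with $b<n$. By Lemma 2.2 and (7), the module $H_n$ is therefore generated in degrees of size

$$\le D+(n+1)c\le D+(r-1)c<q .$$

By Lemma 3.1 it is generated by its components of size $\le D$. The sum of these components is stable under the algebra generators of $\mathcal A$, again by Lemma 3.1, because $D+c<q$. So it is all of $H_n$.

ii. This follows from the exact sequence $0\to Z'_\bullet\to Z_\bullet\to Z_S[r]\to0$, using i., Lemma 2.2 and (7). ∎

We call a family of linear forms $\mu_i:F_i\to\mathcal O$, for $i\in S$, *compatible* if the following holds. For every $J\subseteq S$, every continuous $h:N_J(o)\to\mathcal O$, every $a\ge1$, and all $f_i\in\mathbf F_i^J$, we have

$$\sum_{i\in J}f_i\in\varpi^a\mathcal O[\mathbf N^J]\quad\Longrightarrow\quad\sum_{i\in J}\mu_i(h\otimes f_i)\in\varpi^a\mathcal O .$$

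The restrictions of a measure obviously form a compatible family. The point of the following converse is that compatibility only involves congruences between *polynomials*.

**Proposition 3.3:** *For every compatible family $(\mu_i)$ there is a measure $\kappa$ on $N(o)$ with $\kappa|F_i=\mu_i$ for all $i$. If each $\mu_i$ vanishes on $F_i\cap C_{s-1}$, then $\kappa$ can be chosen to vanish on $C_{s-1}$.*

Proof: Suppose that each $\mu_i$ vanishes on $F_i\cap C_{s-1}$, which is no condition for $s=0$. For every $\nu$ of height $s$ the $\mu_i$ then define elements $u_i\in(\mathcal A/Z_i)_\nu$. We show by induction on $|J|$ that there is a $u_J\in\mathcal A_\nu$ which maps to $u_i$ for all $i\in J$. This is clear for $|J|\le1$.

Let $|J|\ge2$. By (3) the problem splits into one problem for each reduced monomial $h$ on $N_J$. This is the corresponding problem for $\mathcal A^J$, in the degree $\nu':=\nu-\deg h$, with the data $\mu_i(h\otimes\cdot)$.

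Suppose first that $|\nu'|\le D$. By Lemma 2.1.ii we have to factor the linear form $\sum_i\mu_i(h\otimes\cdot)$ through the summation map

$$\bigoplus_{i\in J}(\mathbf F_i^J)_{\nu'}\longrightarrow\mathcal O[\mathbf N^J]_{\nu'} .$$

This is a map between finite free $\mathcal O$-modules. By the elementary divisor theorem, compatibility is exactly what is needed.

Suppose now that $|\nu'|>D$. For $i\in J$ let $v_i\in\mathcal A^J_{\nu'}$ solve the problem for $J\setminus\{i\}$. The differences $v_i-v_j\in Z^J_{J\setminus\{i,j\}}$ form, up to the usual signs, a cycle in $Z^J_\bullet$. By Prop. 3.2.i it is a boundary. So there are $z_i\in Z^J_{J\setminus\{i\}}$ of degree $\nu'$ with $v_i-v_j=z_i-z_j$. The element $v_i-z_i$ is independent of $i$ and solves the problem for $J$.

For $J=S$ we obtain a linear form on $C_s/C_{s-1}$ which agrees with every $\mu_i$. By Lemma 2.1.i it extends to a measure $\kappa_s$ vanishing on $C_{s-1}$. The family $(\mu_i-\kappa_s|F_i)$ is compatible and vanishes on the $F_i\cap C_s$, so we may repeat the argument. The sum $\kappa_s+\kappa_{s+1}+\cdots$ is finite on each reduced monomial and hence defines a measure $\kappa$. It agrees with $\mu_i$ on a dense submodule of $F_i$, and therefore on $F_i$. ∎

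**Corollary 3.4:** *There is a nonzero measure on $N(o)$ which vanishes on every $F_i$.*

Proof: The rank of $C_s$ has order of growth $s^{[L:\mathbb Q_p]\dim N}$, and the rank of $F_i\cap C_s$ has smaller order. So $Z_S$ contains a nonzero homogeneous element, say of height $s$. Lift it to a measure $\kappa'$ vanishing on $C_{s-1}$. By Prop. 3.3 there is a measure $\kappa''$ which vanishes on $C_s$ and agrees with $\kappa'$ on every $F_i$. Take $\kappa'-\kappa''$. ∎

**Example:** The complex $Z_\bullet$ need not be exact, however large $p$ is. Let $L$ be ramified, $G=GL_3$, and $\rho$ the $L$-rational adjoint representation. Let $x,y,z$ be the entries $(1,2)$, $(2,3)$, $(1,3)$ on the upper triangular group $N$. The coefficient of $\pi$ defines a derivation $\partial:\mathbf o(A)\to A$ for $k$-algebras $A$.

The function $\partial z-x\,\partial y$ has degree at most one along the cosets of both simple root groups, so it lies in the reductions of both $\mathbf F_1$ and $\mathbf F_2$. It does not lie in the reduction of $\mathbf F_1\cap\mathbf F_2$, which consists of polynomials in $x,y,z$. Hence $\mathbf F_1+\mathbf F_2$ is not saturated, and $Z_\bullet$ has homology in degree $\alpha_1+\alpha_2$.

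## 4. Extension to the flag variety

**Lemma 4.1:** *There is an $\mathcal O$-linear map $\epsilon:\mathcal O[\mathbf N]\to C(U)$ such that $\epsilon(f)$ agrees with $f$ on $N(o)$ and such that $\epsilon(\mathbf F_i)\subseteq F_i(U)$ for all $i$.*

Proof: Let $\mathcal E$ be the $p$-adic completion of $\mathcal O((t))$, and let $\mathrm{ct}:\mathcal E\to\mathcal O$ be the constant term. The rings $\mathbf o(\mathcal O[[t]])$ and $\mathbf o(\mathcal E)$ are local, with residue fields $k$ and $k((t))$ respectively.

For every $\bar u\in G(k)$, the $n\in\bar N_k$ for which $n\bar u$ lies in the big cell form a nonempty open subset. So there is a nonzero polynomial on $\bar N_k$ outside whose zeros this condition holds for all $\bar u$ simultaneously. Number the negative roots $\beta_1,\beta_2,\dots$, and put

$$g:=\prod_jx_{\beta_j}([t^{a^j}])\in\mathbf G(\mathcal O[[t]]).$$

If the integer $a$ is large, our polynomial does not vanish at the image of $g$ in $\bar N(k((t)))$. Then $gu$ lies in the big cell $(\mathbf N\bar{\mathbf P})(\mathcal E)$ for *every* $u\in U$. Using (4) we define

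$$\epsilon(f)(u):=\mathrm{ct}\,f(gu).$$

Modulo a given power of $\varpi$ this depends only on the image of $u$ over a finite quotient of $o$. Hence $\epsilon(f)$ is continuous, and by (4) it lies in $C(U)$.

If $u\in N(o)$ then $gu$ lies in the big cell already over $\mathcal O[[t]]$. The constant term is then the value at $t=0$, which is $f(u)$.

Finally let $f\in\mathbf F_i$. Then $f=\langle\phi\rangle$ for a $\bar{\mathbf P}_i$-equivariant regular map $\phi$ from the generic fiber of $\mathbf N_i\bar{\mathbf P}_i$ to $E_i$. The map $\phi'(u):=\mathrm{ct}\,\phi(gu)$ is $\bar P_i(o)$-equivariant and satisfies $\langle\phi'\rangle=\epsilon(f)$. It is continuous because $\epsilon(f)$ is. ∎

**Proposition 4.2:** *Let $\mu:C(U)\to\mathcal O$ be a linear form. Suppose that, for every $i$, it kills those elements of $F_i(U)$ which vanish on $N(o)$. Then there is a measure $\kappa$ on $N(o)$ such that*

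$$\mu(F)+\kappa(F|N(o))=0\qquad\text{for all } i \text{ and all } F\in F_i(U).$$

Proof: Let $\epsilon^J$ be the map of Lemma 4.1 for $M_J$. Given a continuous $h:N_J(o)\to\mathcal O$ and $f\in\mathcal O[\mathbf N^J]$, we define $\epsilon(h,f)\in C(U)$ as follows. It vanishes outside the compact open subset $N_J(o)M_J(o)\bar N_J(o)$ of $U$, and on this subset it is given by

$$\epsilon(h,f)(nu\bar n):=h(n)\,\epsilon^J(f)(u).$$

It restricts to $h\otimes f$ on $N(o)$. It lies in $F_i(U)$ if $i\in J$ and $f\in\mathbf F_i^J$.

The case $J=\{i\}$ shows that the restriction map $F_i(U)\to F_i$ is surjective. By assumption $\mu$ therefore induces linear forms $\mu_i:F_i\to\mathcal O$. They are compatible, since

$$\sum_{i\in J}\mu_i(h\otimes f_i)=\mu\Big(\epsilon\Big(h,\sum_{i\in J}f_i\Big)\Big).$$

Now apply Prop. 3.3 to the family $(-\mu_i)$. ∎

## 5. A measure on the basic affine space

Let $\Delta\in o[G]$ be the regular function with $\Delta(nt\bar n)=(2\eta)(t)^{-1}$. The open subscheme on which it is invertible is the big cell. Let $G^1\subseteq G$ be the subgroup on which all rational characters have absolute value one.

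**Proposition 5.1:** *There is a bounded linear form $\ell$ on $\mathcal I$ with the following properties:*

*i. $\ell$ vanishes on every $\mathcal I_i$;*

*ii. $\ell(F)=0$ if $F$ vanishes on $G^1$;*

*iii. there is a nonzero measure $\kappa$ on $N(o)$ such that $\ell(F)=\kappa(F|N(o))$ for all $F$ supported in $\{|\Delta|\le1\}$.*

Proof: For each $x\in G/U=P/P(o)$ choose a representative $b_x\in P$, with $b_x=1$ for the base point. Put $\|x\|:=|\Delta(b_x)|$ and $\Omega_x:=b_xP(o)\bar N$. The open sets $\Omega_x$ partition the big cell, and

$$|\Delta|\le\|x\|\ \text{ on } b_xU\bar N,\ \text{ with equality exactly on }\Omega_x. \tag{8}$$

Suppose we are given measures $\kappa_x$ on $N(o)$, with $\kappa_x=0$ for $\|x\|<1$. We put

$$\ell(F):=\sum_x\kappa_x\big(F(b_x\,\cdot)|N(o)\big).$$

The $\Omega_x$ with $\|x\|\ge1$ form a disjoint open covering of the closed set $\{|\Delta|\ge1\}$. So the sum is finite, and $\ell$ is a bounded linear form. We consider the conditions

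$$\ell(b_xF)=0\qquad\text{for all } i\text{ and all }F\in F_i(U). \tag{$*_x$}$$

By (8), the condition $(*_x)$ involves only $\kappa_x$ and the $\kappa_y$ with $\|y\|<\|x\|$.

The Iwasawa decomposition of $M_i$ shows that the sets $b_yN(o)M_i(o)\bar N_i$ partition $N_i\bar P_i$. They are open, and compact modulo $\bar N_i$. For $\phi\in\mathcal J_i$ let $\phi_y$ be the product of $\phi$ with the characteristic function of the set with index $y$. Then $R_i\phi_y\in K\cdot b_yF_i(U)$, and on the big cell we have $R_i\phi=\sum_yR_i\phi_y$ pointwise.

If $\phi_y\ne0$ then the support of $\phi$ meets $\Omega_y$. This happens for only finitely many $y$ with $\|y\|\ge1$. The terms with $\|y\|<1$ vanish on $\{|\Delta|\ge1\}$. Hence

$$\ell(R_i\phi)=\sum_y\ell(R_i\phi_y). \tag{9}$$

In particular, i. holds as soon as all the $(*_x)$ hold.

We now choose the $\kappa_x$ by induction on $\|x\|$, which takes its values in $|\pi|^{\mathbb Z}$. At the base point we take the measure $\kappa$ of Cor. 3.4, and at all other $x$ with $\|x\|\le1$ we take zero. This ensures iii., as well as $(*_x)$ for $\|x\|\le1$.

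Let $\|x\|>1$. Let $\ell'$ be the linear form defined by the $\kappa_y$ with $\|y\|<\|x\|$, and put $\mu(F):=\ell'(b_xF)$ for $F\in C(U)$. We check the assumption of Prop. 4.2. If $F\in F_i(U)$ vanishes on $N(o)$, then $b_xF=R_i\phi$ where $\phi$ is supported on $b_xU\bar N_i$ and $\phi_x=0$. By (8), every $y$ with $\phi_y\neq0$ satisfies $\|y\|<\|x\|$. For these $y$ the form $\ell'$ satisfies $(*_y)$. So (9), applied to $\ell'$, gives $\mu(F)=0$.

Prop. 4.2 now provides a $\kappa_x$ for which $(*_x)$ holds. If $b_x\notin G^1$ then $\mu=0$ by induction, and we take $\kappa_x=0$. This gives ii. ∎

## 6. Bounded eigenfunctionals

**Theorem 6.1:** *Assume (H). For every character $\zeta:\mathcal B\to K$ the Banach space $B_{\xi,\zeta}$ is nonzero.*

Proof: We have to find a nonzero bounded linear form on $\mathrm{ind}_U^G(\rho)$ on which $\mathcal H$ acts through $\zeta$.

*Step 1: Reduction to connected center.* Embed $G$ into a split group $G'$ with the same derived group and with connected center, and extend the $\xi_\tau$ to its maximal torus. This does not change (H). Choose a group $\Lambda_0$ of central cocharacters such that $\Lambda\oplus\Lambda_0$ has finite index in $\Lambda'$.

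Represent $\zeta$ by a homomorphism $z$ as in (S3), and extend $z$ to $\Lambda'$ so that it is trivial on $\Lambda_0$. The inequalities in (S3) persist, because they may be tested on positive multiples of $\lambda$ and are unaffected by $\Lambda_0$. So, after enlarging $K$, the character $\zeta$ extends to a character $\zeta'$ of $\mathcal B'$.

Since $U'\lambda(\pi)U'/U'=U\lambda(\pi)U/U$ for $\lambda\in\Lambda$, the inclusion $\mathrm{ind}_U^G(\rho)\subseteq\mathrm{ind}_{U'}^{G'}(\rho)$ is $\mathcal H$-linear. A nonzero bounded $\zeta'$-eigenfunctional has a $G'$-translate which is nonzero on the functions supported on $U'$, and the restriction of this translate is as required. We may therefore assume that $G$ has connected center.

*Step 2: Coordinates.* The lattice $\Lambda$ now has a basis $\lambda_1,\dots,\lambda_l$ with $\langle\alpha_i,\lambda_j\rangle=-\delta_{ij}$. With $\sigma_j:=\sigma_{\lambda_j}$ we have

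$$\mathcal H=K[\sigma_1,\dots,\sigma_r,\sigma_{r+1}^{\pm1},\dots,\sigma_l^{\pm1}].$$

The $p$-adic completion $\mathcal O\langle\Lambda\rangle$ of $\mathcal O[\Lambda]$ acts on the completion $\widehat{\mathcal I}$ of $\mathcal I$. By (1) the $\sigma_j$ are units in this ring, and the monomials $\sigma^a$, for $a\in\mathbb Z^l$, form an orthonormal basis of it.

By Lemma 1.1.iii the closure $\widehat{\mathcal I}_i$ of $\mathcal I_i$ is stable under all the $\sigma_j$, and under $e^{\pm\lambda_j}$ for $j\neq i$. For $j\ne i$ it is then also stable under

$$\sigma_j^{-1}=e^{-\lambda_j}\sum_{n\ge0}(1-e^{-\lambda_j}\sigma_j)^n .$$

Together with Lemma 1.1.ii this shows that

$$\sigma^{-a}Rf\in\widehat{\mathcal I}_i\qquad\text{whenever } a_i\le0. \tag{10}$$

By (S2) the numbers $\zeta_j:=\zeta(\sigma_j)$ lie in $\mathcal O$, and they are units for $j>r$. Put $J:=\{j:|\zeta_j|<1\}\subseteq S$ and $M:=M_J$. Let $\ell^J$ be the linear form of Prop. 5.1 for the group $M$, and let $\kappa$ be the associated measure on $N^J(o)$. We define $\ell(F):=\ell^J(F|M)$ and extend $\ell$ continuously to $\widehat{\mathcal I}$. For $i\in J$ the restriction to $M$ commutes with $R_i$. So $\ell$ vanishes on $\widehat{\mathcal I}_i$ for these $i$.

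*Step 3: The generating series.* For $f\in\mathrm{ind}_U^G(\rho)$ put

$$\Phi(f):=\sum_{a\in\mathbb Z^l}\ell(\sigma^{-a}Rf)\,X^a .$$

The coefficients are bounded by a constant multiple of $\|f\|$, and Lemma 1.1.i gives

$$\Phi(\sigma_j*f)=X_j\,\Phi(f). \tag{11}$$

We claim that $\Phi(f)$ converges on the affinoid

$$Y:=\{|X_j|\le|\varpi|\text{ for }j\in J,\quad |X_j|=1\text{ for }j\notin J\}.$$

By (10), only exponents with $a_j>0$ for all $j\in J$ occur. It remains to see that, for fixed $(a_j)_{j\in J}$, the coefficients tend to zero.

By Prop. 5.1.ii we have $\ell(e^\lambda Rf)=0$ unless the image of $\lambda(\pi)$ in $M/M^1$ lies in a finite set depending on $f$. By (1) and the binomial series, $\sigma^{-a}$ is congruent modulo $\varpi^n$ to an element supported on $-\sum a_j\lambda_j+\Lambda_n$, where the finite set $\Lambda_n\subseteq\Lambda$ does not depend on $a$. The $\lambda_j(\pi)$ with $j\notin J$ are linearly independent in $M/M^1$. This proves the claim. So $\Phi$ is a bounded linear map into the affinoid algebra of $Y$.

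*Step 4: The map $\Phi$ is nonzero.* Since $\kappa\ne0$, there are an $n\in N^J(o)$ and a $t=\lambda(\pi)$, with $\lambda$ dominant, such that the coset $ntN^J(o)t^{-1}$ has nonzero measure. Let $v\in E$ be the highest weight vector with $\langle v\rangle=1$. Let $f$ be the function supported on $ntU$ with $f(nt)=v$.

The restriction of $e^\lambda Rf$ to $M$ is supported on $ntM(o)t^{-1}\bar N^J$, where $|\Delta^J|\le1$. By (8) its restriction to $N^J(o)$ is the characteristic function of the above coset. So $\ell(e^\lambda Rf)\ne0$ by Prop. 5.1.iii. Expanding $e^\lambda$ in the basis $\sigma^a$ we see that $\Phi(f)\ne0$.

*Step 5: Specialization.* The point $(\zeta_j)_j$ lies on the smooth connected affinoid $Y$. For a multi-index $a\geq 0$ let $\Phi_a(f)$ be the coefficient of $\prod(X_j-\zeta_j)^{a_j}$ in the Taylor expansion of $\Phi(f)$ at this point. Each $\Phi_a$ is a bounded linear form, and by Step 4 not all of them are zero. Choose $a$ of minimal total degree with $\Phi_a\neq0$. Then (11) gives $\Phi_a(\sigma_j*f)=\zeta_j\Phi_a(f)$ for all $j$ and all $f$. ∎

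**Remark:** The proof uses (H) only for the Levi subgroup $M_J$ determined by $\zeta$.

**Corollary 6.2:** *Assume (H). Let $\zeta:\mathcal H\to K$ be a character for which the locally algebraic representation $H_{\xi,\zeta}:=K_\zeta\otimes_{\mathcal H}\mathrm{ind}_U^G(\rho)$ is irreducible. Then $H_{\xi,\zeta}$ has a $G$-invariant norm if and only if $\zeta$ extends continuously to $\mathcal B$.*

Proof: If $\zeta$ extends, then the quotient seminorm on $H_{\xi,\zeta}$ is nonzero by Thm. 6.1. Its kernel is a subrepresentation, so it is a norm. Conversely, any invariant norm is bounded by a multiple of the quotient seminorm. The latter is then nonzero, which forces $|\zeta(\psi)|\le\|\psi\|$ for all $\psi\in\mathcal H$. ∎

The corollary applies to the tensor product of $\rho$ with any irreducible unramified principal series representation ([Kat] Thm. 3.2; cf. [ST] §5). For $G=GL_n$ the condition on $\zeta$ is equivalent to the existence of a weakly admissible filtration of the corresponding Hodge type ([BS] §3). In the range (H) the corollary is thus the generic crystalline case of the Breuil–Schneider conjecture, together with its analog for all split groups.
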